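\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\renewcommand{\qedsymbol}{\textit{Q.E.D.}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Remark}{\medskip\noindent\textit{Remark}:\enspace}

\title{The First Integrals of the $n$ Body Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Newtonian $n$ body problem has no real analytic, or even real meromorphic, first integral besides the classical ones. This holds for every $n\geq3$, in every dimension $d\geq2$, and for all positive masses, and it remains true on each level of negative energy. No parameter is assumed to be small, and the integral is not assumed to extend to the complex phase space. As a consequence, when $d\leq n$, every differential operator commuting with the quantum Hamiltonian is a polynomial in the Hamiltonian and the angular momenta. Both results apply to Coulomb systems such as helium. The proof continues the return map of a periodic orbit analytically to weak coupling, where it is described by elliptic integrals built from the $n$ body matrix.
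\end{abstract}

\section{The Classical Integrals.}

Once the center of mass has been fixed, the known conserved quantities of the $n$ body problem are the energy and the angular momentum. For two bodies there is also the Laplace--Runge--Lenz vector, which accounts for both the closed orbits of Kepler and the spectrum of hydrogen. Whether anything comparable exists for three or more bodies is one of the oldest questions of mechanics, \cite{Poincare,Wintner}.

The question arises again in the work of Miller, Turbiner, and Escobar-Ruiz, \cite{MTE,ELTM}, who use the Euclidean symmetry to pass to the interpoint distances, and find hidden symmetries of the resulting kinetic energy. Grinberg and Olver, \cite{GO}, proved that its coefficients, which form the \emph{$n$ body matrix}, define a Riemannian metric, and asked about the consequences for the classical and quantum problems. The first thing one wants to know about such a reduction is whether the problem, with its potential included, has a further conservation law that would let the reduction continue. We show that it does not.

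Throughout, $n\geq3$, $d\geq2$, and $m_1,\ldots,m_n>0$. The configuration space is
$$X=\Big\{x=(x_1,\ldots,x_n)\in(\R^d)^n\ \Big|\ \sum m_ix_i=0\Big\},\qquad \langle x,y\rangle=\sum m_i\,x_i\cdot y_i,$$
and $D=d(n-1)$ is its dimension. Gradients refer to this inner product. The letters $a,b$ denote pairs of bodies. If $a=\{i,j\}$ with $i<j$, we write $x_a=x_i-x_j$ and $r_a=|x_a|$. Two pairs are \emph{adjacent} if they have exactly one body in common. On the connected open set $\Omega\subset X$ of configurations without collisions, consider
\begin{equation}\label{newton}
\ddot x=\nabla U(x),\qquad U(x)=\sum_a\frac{\kappa_a}{r_a},
\end{equation}
where the $\kappa_a$ are nonzero real constants. The \emph{Newtonian} case is $\kappa_{\{i,j\}}=m_im_j$. The energy and angular momentum are the functions
$$H=H_0-U,\qquad H_0=\tfrac12\langle v,v\rangle,\qquad L=\sum m_i\,x_i\wedge v_i$$
on the phase space $\Omega\times X$. Let $\nu$ be the maximal rank of their differentials. The rank of $dL$ at a point is the dimension of its $O(d)$ orbit, and the flow is generically not tangent to these orbits. So $\nu$ exceeds the dimension of a generic orbit by one: $\nu=2$ in the plane, and $\nu=4$ in space.

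\begin{Definition}
A function is \emph{real meromorphic} if it is locally a quotient of real analytic functions, which may be complex valued. It is a \emph{first integral} if the vector field of \eqref{newton} annihilates it. A first integral $f$ is \emph{classical} if $df$, $dH$, $dL$ have rank at most $\nu$ wherever $f$ is analytic.
\end{Definition}

Thus, near a generic point, a classical integral is a function of $H$ and $L$.

Bruns, \cite{Bruns}, proved that the algebraic first integrals of the Newtonian problem are classical. Painlev\'e, \cite{Painleve}, required algebraicity only in the velocities, and a complete modern treatment of Bruns' theorem is due to Julliard-Tosel, \cite{JT}. Poincar\'e, \cite{Poincare}, turned to analytic integrals. His theorem, however, concerns integrals that also depend analytically on a small mass parameter, and says nothing about any fixed choice of the masses.

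Later work has gone in two directions. The first uses the monodromy or the differential Galois group of the variational equations, \cite{Z1,MRS}. It proves nonintegrability for three bodies, \cite{Tsygvintsev,BW,MP}, for equal masses, \cite{Combot}, and, most recently, for the planar $n$ body problem, \cite{MPC}. These theorems concern integrals that are meromorphic along a \emph{complex} orbit, and a real analytic function need not extend that far. The second direction constructs real horseshoes in the three body problem, \cite{Moser,Moeckel}; the construction of Guardia, Mart\'in, Paradela, and Seara, \cite{GMPS}, works in the plane whenever the masses are not all equal. To our knowledge, the real analytic question has remained open for $n\geq4$ bodies with arbitrary masses. Our main result settles it.

\begin{Theorem}\label{main}
Consider the Newtonian $n$ body problem, with any $n\geq3$, $d\geq2$, and any positive masses.
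\begin{enumerate}
\item[\rm(a)] Every real meromorphic first integral on the phase space is classical.
\item[\rm(b)] Every real meromorphic first integral on a level $H=h<0$ is, near a generic point, a function of $L$.
\item[\rm(c)] If $d=2$, every real meromorphic first integral on a level $L=\ell\neq0$ is, near a generic point, a function of $H$.
\end{enumerate}
\end{Theorem}

This is a special case of a more local and more general statement. A \emph{planar central configuration} is a point $c\in\Omega$, with all $c_i\in\R^2\subset\R^d$, such that $\nabla U(c)=-\lambda c$. If its \emph{multiplier} $\lambda$ is positive, a dilation makes $\lambda=1$, and we then call $c$ \emph{normalized}. Let $J$ be the rotation of $\R^2$ through a right angle. The solution with initial value $(c,\sigma Jc)$ keeps its shape, while the bodies describe similar Kepler conics. It is periodic when $0<|\sigma|<\sqrt2$. At the two ends of this family, it is a total collapse when $\sigma=0$, and parabolic when $\sigma=\sqrt2$.

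\begin{Theorem}\label{general}
Suppose that $U$ has a normalized planar central configuration $c$. Let $\mathcal U$ be a connected open subset of the phase space that is a union of orbits and contains one of the points $(c,0)$, $(c,\sqrt2\,Jc)$. Then every real meromorphic first integral on $\mathcal U$ is classical.
\end{Theorem}

\begin{proof}[Proof of Theorem \ref{main}]
A minimum of $U$ among planar configurations with $\langle x,x\rangle=1$ is central, with positive multiplier. This gives (a). The scaling $(x,v)\mapsto(\rho^2x,v/\rho)$ takes orbits to orbits, and multiplies $H$ by $\rho^{-2}$ and $L$ by $\rho$. Hence an integral as in (b) has a scale invariant extension to the connected set $\{H<0\}$, which contains $(c,0)$. In (c) we may assume $\ell>0$, after a reflection. The integral then extends to the connected set $\{L>0\}$, which contains $(c,\sqrt2\,Jc)$. Now apply Theorem \ref{general}.
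\end{proof}

\Remark Some hypothesis on $\mathcal U$ is needed. On an open set of escaping orbits, the asymptotic velocities are additional smooth first integrals, \cite{FKM}.

\medskip

The quantum Hamiltonian is $\widehat H=-\frac12\Delta-U$, where $\Delta$ is the Laplacian of $X$. It commutes with the angular momentum operators $\widehat L$.

\begin{Theorem}\label{quantum}
Let $2\leq d\leq n$, and suppose that $U$ has a planar central configuration with nonzero multiplier. Then every linear differential operator with smooth coefficients on $\Omega$ that commutes with $\widehat H$ is a polynomial in $\widehat H$ and the components of $\widehat L$.
\end{Theorem}

The range of dimensions includes $d=2$, $d=3$, and $d=n-1$. For example, place $N=n-1$ electrons on a regular polygon centered at a nucleus of charge $Z$ and finite mass. This configuration is central, and its multiplier has the sign of $Z-\frac14\sum_{j=1}^{N-1}\csc(\pi j/N)$. In particular, Theorems \ref{general} and \ref{quantum} both apply to helium and to all two electron ions with $Z\geq1$.

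Here is the idea of the proof. A first integral is invariant under the return maps of the periodic orbits just described. These maps depend analytically on $\sigma$, but they branch at $\sigma=0$ and $\sigma=\sqrt2$, where the integral does not. So the integral must be invariant under two different branches. We continue both to weak coupling, compute their first nontrivial terms, and show that these generate too many vector fields to leave room for another invariant. The use of monodromy to obstruct integrals is due to Ziglin, \cite{Z1}, who also applied it to real analytic integrals in certain other systems, \cite{Z2}. Jets of arbitrary order were brought in by Morales-Ruiz, Ramis, and Sim\'o, \cite{MRS}, and the orbits we use are those of \cite{Tsygvintsev,BW}. The passage to weak coupling is in the spirit of Bruns.

\section{Two Return Maps.}

Fix a normalized planar central configuration $c$. It is convenient to keep the initial point
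$$P=(c,Jc)$$
fixed and to vary a coupling constant $g$. Thus we consider $\ddot x=g\nabla U(x)$, with Hamiltonian $H_g=H_0-gU$ and local flow $\phi_g^t$. We write $X_f$ for the Hamiltonian vector field of $f$. If $f$ is a first integral of \eqref{newton}, then $f(x,\sigma v)$ is a first integral for $g=\sigma^{-2}$, whatever the sign of $\sigma$. All variables may now be complex, with the dot product extended bilinearly. Along a complex solution, the square roots $r_a$ are continued together with $x$.

Set $g=\frac12(1-k^2)$, with $k\neq0$. In terms of the true anomaly $\theta$, the solution through $P$ is the Kepler motion with inverse radius $g+(1-g)\cos\theta$ and unit angular momentum. With $\tau=\tan\frac12\theta$, it becomes
\begin{equation}\label{kepler}
x=\frac{(1-\tau^2)\,c+2\tau\,Jc}{1-k^2\tau^2},\qquad
r_a=\frac{1+\tau^2}{1-k^2\tau^2}\,|c_a|,\qquad
dt=\frac{2(1+\tau^2)\,d\tau}{(1-k^2\tau^2)^2}.
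\end{equation}
It is regular on the Riemann sphere, except at the collisions $\tau=\pm i$ and the poles $\tau=\pm1/k$.

Let $\gamma_\pm$ be the loop that leaves $\tau=0$ in the direction $e^{\pm i\pi/4}$, follows that straight line through $\infty$, and returns to $0$. It avoids the four singular points when $k$ lies in the sector
$$\Sigma_\pm=\{\,k\neq0\mid|\arg k\mp\pi/4|<\pi/2\,\}.$$
Integrating the equations of motion along $\gamma_\pm$, with $dt$ as in \eqref{kepler}, gives a germ of a biholomorphism $\Pi_\pm$ that fixes $P$. It preserves $H_g$ and $L$, and depends holomorphically on $k\in\Sigma_\pm$.

The sector $\Sigma_\pm$ contains one half of the imaginary axis. When $k$ is imaginary, $g>\frac12$, the real orbit is periodic, and all four singular points are imaginary. In that case $\gamma_\pm$ can be deformed to the real line, and $\Pi_\pm$ is the real flow over one period. Both maps are defined on
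$$\Sigma=\Sigma_+\cap\Sigma_-,$$
which contains the positive real axis, and there they correspond to different loops.

\begin{Lemma}\label{two}
Let $f$ be a real meromorphic first integral on the set $\mathcal U$ of Theorem \ref{general}. Write $f=f_1/f_2$, with $f_1,f_2$ holomorphic on a small complex ball about the given point $(c,0)$ or $(c,\sqrt2\,Jc)$. Then there are a number $k_0>0$ and a function $\sigma(k)$, holomorphic near $k_0$ and satisfying $\sigma^2g=1$, with the following properties. The point $(c,\sigma(k_0)Jc)$ lies in the ball, and, for $k$ near $k_0$, the germs
$$F_j(x,v)=f_j(x,\sigma(k)\,v),\qquad F=F_1/F_2$$
at $P$ satisfy
\begin{equation}\label{invariance}
F\circ\Pi_+=F,\qquad F\circ\Pi_-=F,\qquad X_{H_g}F=0.
\end{equation}
\end{Lemma}

\begin{proof}
For the point $(c,0)$, take
$$\sigma(k)=i\sqrt2\,k^{-1}(1-k^{-2})^{-1/2}\qquad\text{on}\qquad A=\{|k|>k_1\},$$
with $k_1$ large. For the point $(c,\sqrt2\,Jc)$, take
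$$\sigma(k)=\sqrt2\,(1-k^2)^{-1/2}\qquad\text{on}\qquad A=\{0<|k|<k_1\},$$
with $k_1$ small. In either case $\sigma$ is holomorphic on $A$, the point $(c,\sigma Jc)$ lies in the ball, and the Taylor coefficients of $F_1,F_2$ at $P$ are holomorphic on $A$. The last equation in \eqref{invariance} follows from $X_Hf=0$.

If $k\in A$ is imaginary, then $\sigma$ is real, and the periodic orbit through $(c,\sigma Jc)$ lies in $\mathcal U$. Hence $F$ is invariant under the real flow over one period. Every Taylor coefficient at $P$ of
$$(F_1\circ\Pi_\pm)\,F_2-F_1\,(F_2\circ\Pi_\pm)$$
is therefore a holomorphic function on the connected set $A\cap\Sigma_\pm$ that vanishes on a segment of the imaginary axis. So it vanishes identically. Any positive $k_0\in A$ will do.
\end{proof}

This lemma is the only place where the real dynamics is used.

\section{Weak Coupling.}

We next expand $\Pi_\pm$ at $k=1$, where $g=0$ and the bodies move on straight lines. For $(x,v)$ near $P$ and a pair $a$, put
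\begin{equation}\label{pq}
\begin{gathered}
q_a(t)=(x_a+tv_a)\cdot(x_a+tv_a),\qquad
\ell_a=(x_a\cdot x_a)(v_a\cdot v_a)-(x_a\cdot v_a)^2,\\
p_a(t)=\big((x_a+tv_a)\cdot v_a\big)(x_a+tv_a)-q_a(t)\,v_a,\qquad r_a(t)=\sqrt{q_a(t)}.
\end{gathered}
\end{equation}
At $P$ we have $q_a=|c_a|^2(1+t^2)$. So $q_a$ has one root inside each of the positively oriented circles $\delta_\pm$ of radius $\frac12$ about $t=\pm i$. Outside these circles we choose the $r_a(t)$ coherently, so that $r_ar_b$ is single valued and asymptotic to $|v_a|\,|v_b|\,t^2$. Here $|v_a|$ denotes the branch of $\sqrt{v_a\cdot v_a}$ that is positive at $P$.

Direct differentiation gives
$$\frac d{dt}\,\frac{p_a}{\ell_ar_a}=\frac{x_a+tv_a}{r_a^3}.$$
Consequently, $\nabla U(x+tv)$ has an algebraic primitive $G(t)$, obtained by replacing each $(x_a+tv_a)/r_a^3$ by $p_a/(\ell_ar_a)$. It changes sign when all the $r_a$ do. Moreover,
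\begin{equation}\label{GG}
\langle G,G\rangle=\sum_{a,b}\beta_{ab}\,\kappa_a\kappa_b\,\frac{p_a\cdot p_b}{\ell_a\ell_b\,r_ar_b},
\end{equation}
where $\beta_{aa}=1/m_i+1/m_j$ for $a=\{i,j\}$, while $\beta_{ab}=\pm1/m_i$ if $a,b$ are adjacent at the body $i$, and $\beta_{ab}=0$ if they are disjoint. We define two holomorphic functions near $P$:
\begin{equation}\label{WR}
W(x,v)=U(v),\qquad R(x,v)=\oint_{\delta_+}\langle G,G\rangle\,dt-\oint_{\delta_-}\langle G,G\rangle\,dt.
\end{equation}
Since $p_a\cdot p_a=\ell_aq_a$, the diagonal terms of \eqref{GG} are independent of $t$, and only adjacent pairs contribute to $R$.

\Remark The $n$ body matrix $B^{(n)}$ of \cite{MTE,GO} has entries $2\beta_{ab}\,x_a\cdot x_b$. In the plane, $p_a=-(x_a\wedge v_a)\,J(x_a+tv_a)$. Hence \eqref{GG} is half the quadratic form of $B^{(n)}$, taken at the configuration $x+tv$ and evaluated on the vector with entries $\kappa_a/\big((x_a\wedge v_a)\,r_a\big)$. For two bodies there are no off-diagonal entries, and $R=0$.

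\begin{Lemma}\label{expand}
There is a holomorphic function $T(g)$, with $T(0)=0$, such that, as operators on functions near $P$,
$$\Pi_+^*=1+T(g)\,X_{H_0}\pm2\pi i\,g\,X_W+O(g^2),\qquad
(\Pi_-\circ\Pi_+)^*=1\pm g^2X_R+O(g^3).$$
\end{Lemma}

The signs will not matter.

\begin{proof}
Let $T_\pm=\int_{\gamma_\pm}dt$. The form $dt$ in \eqref{kepler} has just two poles. One lies to the left of $\gamma_+$ and the other to the left of $\gamma_-$, so $T_++T_-=0$. When $k=1$, the form is exact, with $t=2\tau/(1-\tau^2)$. Thus $T=T_+$ vanishes at $g=0$.

For a loop $\gamma$ based at $\tau=0$ and avoiding $\pm1,\pm i$, and for small $g$, let $M_\gamma$ be the map obtained by following the solutions of $\ddot x=g\nabla U$ along the \emph{closed} path $t=2\tau/(1-\tau^2)$. It depends only on the homotopy class of $\gamma$, and commutes with $\phi_g^t$ for small $t$. The two time paths along $\gamma_\pm$ are uniformly close, and their endpoints differ by $T_\pm$. Therefore
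$$\Pi_\pm=\phi_g^{T_\pm}\circ M_{\gamma_\pm},\qquad\text{and so}\qquad\Pi_-\circ\Pi_+=M_{\gamma_+\gamma_-}.$$
Let $\alpha_\pm$ and $\varepsilon$ be the loops that run along the axes from $0$ to $\pm i$ and to $-1$ respectively, circle once counterclockwise, and return. Then $\gamma_+\simeq\alpha_+\varepsilon$ and $\gamma_-^{-1}\simeq\varepsilon\alpha_-$, whence
\begin{equation}\label{loops}
\gamma_+\gamma_-\simeq\alpha_+\,\varepsilon\,\alpha_-^{-1}\varepsilon^{-1}.
\end{equation}

Write the position as $x+tv$ and the velocity as $v$. Then $(x,v)$ evolves under the time dependent Hamiltonian $-g\,U_t$, where $U_t(x,v)=U(x+tv)$. The first order term of $M_\gamma$ is thus generated by $-g\int U_t\,dt$. The image of $\varepsilon$ goes once around $t=\infty$, where $U_t=\pm U(v)/t+O(t^{-2})$. So its integral is $\pm2\pi i\,W$.

The loop $\alpha_\pm$ is conjugate to one whose image is the circle $\delta_\pm$ traversed twice. After one turn all the $r_a$ change sign. So the integrals of $U_t$, $G$, $G'$, and $tG'$ over the double circle vanish. In particular $M_{\alpha_\pm}=\mathrm{id}+O(g^2)$, which proves the first formula, and conjugation does not affect the term of order $g^2$. When the first order term vanishes, the second order term of the Picard expansion is generated, up to a universal sign, by
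$$\frac{g^2}2\iint_{t'<t}\{U_t,U_{t'}\}\,dt'\,dt
=-\frac{g^2}2\iint_{t'<t}(t-t')\,\langle G'(t),G'(t')\rangle\,dt'\,dt,$$
where $t'<t$ refers to the order along the double circle. Let $E$ be a primitive of $G$, which is single valued there. The inner integral of $(t-t')G'(t')$ is $E(t)$ plus an affine function of $t$, and the latter contributes nothing. An integration by parts turns the expression into $g^2\oint_{\delta_\pm}\langle G,G\rangle\,dt$. The second formula now follows from \eqref{loops}.
\end{proof}

The flow of $X_W$ is $(x,v)\mapsto(x+s\nabla U(v),v)$. The iterated Poisson brackets of $R$ with $W$ are therefore, up to sign, the functions
\begin{equation}\label{Rj}
R_j(x,v)=\frac{d^j}{ds^j}\bigg|_{s=0}R\big(x+s\nabla U(v),v\big),\qquad j=0,1,2,\ldots.
\end{equation}
They are invariant under rotations and free motion. The next theorem says that, together with $H_0$, they contain as many independent functions as these symmetries allow.

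\begin{Theorem}\label{rank}
Arbitrarily close to $P$ there are points at which the differentials $dH_0,dR_0,dR_1,\ldots$ span a space of dimension at least $2D-\nu$.
\end{Theorem}

We postpone its proof to the next section, and deduce the main result. One difficulty remains: the function $F$ of Lemma \ref{two} is known only near $k_0$, and need not continue to $k=1$. We circumvent this algebraically.

\begin{proof}[Proof of Theorem \ref{general}]
Let $\mathcal M$ be the field of meromorphic functions of $k\in\Sigma$. It embeds in the field $\mathcal M_0$ of meromorphic germs at $k_0$. By expansion at $k=1$, it also embeds in the field $\mathcal M_1=\C((g))$ of Laurent series. Let $\mathcal E$ be the quotient of $\mathcal M_0\otimes_{\mathcal M}\mathcal M_1$ by a maximal ideal. This is a field containing both $\mathcal M_0$ and $\mathcal M_1$, compatibly with $\mathcal M$.

Let $z=(z_1,\ldots,z_{2D})$ be affine coordinates centered at $P$, and let $\mathfrak m$ be the maximal ideal of $\mathcal E[[z]]$. The maps $\Pi_\pm^*$ are automorphisms of this ring defined over $\mathcal M$. The series $F_1,F_2$ are defined over $\mathcal M_0$, and \eqref{invariance} holds in the field of fractions of $\mathcal E[[z]]$.

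Let $\Pi$ be either $\Pi_+$ or $\Pi_-\circ\Pi_+$. Since $\Pi$ fixes $P$ and is the identity at $g=0$, the series
$$\log\Pi^*=\sum_{j\geq1}\frac{(-1)^{j-1}}j\,(\Pi^*-1)^j$$
converges $g$-adically. As the logarithm of an automorphism, it is a derivation, that is, a formal vector field with coefficients in $\C[[g,z]]$. We claim that it annihilates $F$. Because $F$ is fixed by all powers of $\Pi^*$, the identity
\begin{equation}\label{linear}
(AF_1)\,F_2=F_1\,(AF_2)
\end{equation}
holds whenever $A$ is a polynomial in $\Pi^*$ with coefficients in $\mathcal E$. Modulo $\mathfrak m^N$, the operator $\Pi^*$ is a finite matrix over the complete field $\mathcal M_1$. The span of its powers is closed, and hence contains its logarithm. So \eqref{linear} holds for $A=\log\Pi^*$ modulo every $\mathfrak m^N$, which proves the claim. In the same way, $\log\Pi^*$ annihilates $H_g$ and $L$.

It follows that $F$, $H_g$, and $L$ are annihilated by
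$$Z_0=X_{H_g},\qquad Z_1=g^{-1}\big(\log\Pi_+^*-T(g)\,X_{H_g}\big),\qquad Z_2=g^{-2}\log(\Pi_-\circ\Pi_+)^*,$$
and hence by all the brackets $(\operatorname{ad}Z_1)^jZ_2$. By Lemma \ref{expand}, these vector fields have coefficients in $\C[[g,z]]$. At $g=0$, the fields $Z_0$ and $(\operatorname{ad}Z_1)^jZ_2$ reduce to $X_{H_0}$ and to nonzero constant multiples of $X_{R_j}$. By Theorem \ref{rank}, some minor of order $2D-\nu$ formed from their components is a nonzero series at $g=0$, and so is nonzero in $\mathcal E[[z]]$.

Therefore $dF,dH_g,dL$ have rank at most $\nu$ over the field of fractions of $\mathcal E[[z]]$. All minors of order $\nu+1$ formed from $F_2\,dF_1-F_1\,dF_2$, $dH_g$, and $dL$ vanish. These minors are defined over $\mathcal M_0$ and are holomorphic near $(P,k_0)$, so we may set $k=k_0$. Since $H(x,\sigma v)=\sigma^2H_g(x,v)$ and $L(x,\sigma v)=\sigma L(x,v)$, the corresponding minors for $f,H,L$ vanish on an open subset of the ball in Lemma \ref{two}. By analytic continuation they vanish on that ball, and then on the connected set $\mathcal U$.
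\end{proof}

\section{Elliptic Periods and Interpoint Distances.}

In this section we prove Theorem \ref{rank}. Write $w=\nabla U(v)$. From now on, the quantities \eqref{pq} are formed with $x+sw$ in place of $x$, and so depend on a complex parameter $s$. We follow the roots of the quadratics $q_a$ as $s$ varies.

For a real planar point $(x,v)$, identify $\R^2$ with $\C$. The roots are then affine functions of $s$:
$$t_a^+(s)=-\frac{x_a+s\,w_a}{v_a},\qquad t_a^-(s)=-\frac{\bar x_a+s\,\bar w_a}{\bar v_a}.$$
Near $P$, the root $t_a^\pm(0)$ is close to $\pm i$.

\begin{Lemma}\label{generic}
Arbitrarily close to $P$ there are real planar points $(x,v)$ with the following properties. No three of the $v_i$ are collinear, and the roots $t_a^\pm(0)$ are all distinct. For any pairs $a,b$, possibly equal, the functions $t_a^+$ and $t_b^-$ have different slopes, and at the value $s=s_{ab}$ where they meet no other two roots coincide.
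\end{Lemma}

\begin{proof}
The difference of slopes $w_a/v_a-\bar w_b/\bar v_b$ is real analytic on the connected space of planar $v$ without collisions. We check that it is not identically zero. If $a\neq b$, let $v_a\to0$ with the other differences bounded away from zero. The first term has exact order $|v_a|^{-3}$, and the second is $O(|v_a|^{-2})$. If $a=b=\{i,j\}$, let a third point approach $v_i$ in a direction not parallel to $v_a$. Then the imaginary part of $w_a/v_a$ is unbounded. So we can fix $v$ near $Jc$, with no three points collinear, such that all these differences are nonzero.

The difference of any two roots at $s=0$ is a nonzero linear form in $x,\bar x$. Since $x_a$ and $x_b$ are not proportional forms when $a\neq b$, the form $t_a^+(0)-t_b^-(0)$ is not proportional to any of the other differences. On the other hand, $s_{ab}$ is a multiple of this form. So no other difference of roots vanishes identically in $x$ at $s=s_{ab}$, and a generic $x$ has the required properties.
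\end{proof}

Fix such a planar point. For each $a,b$, choose a loop $\mu_{ab}$ in the $s$-plane that goes from $0$ nearly to $s_{ab}$, circles it once, and returns the same way, avoiding all values at which two roots coincide.

Let a superscript $\perp$ on $x_a$ or $w_a$ denote the component orthogonal to $v_a$, and put
$$y_a(s)=x_a^\perp+s\,w_a^\perp,\qquad Q_a(s)=y_a\cdot y_a=\ell_a/|v_a|^2.$$
At our planar point, $Q_a$ vanishes only at $s_{aa}$. The following open conditions therefore hold:
\begin{equation}\label{open}
\begin{gathered}
w_a^\perp\cdot v_b\neq0\quad\text{and}\quad Q_a,\ Q_b\text{ have no common root},\qquad\text{for adjacent }a,b,\\
\text{no three of the }v_i\text{ are collinear}.
\end{gathered}
\end{equation}
Now move $(x,v)$ to a nearby generic real point in dimension $d$. If the move is small, then \eqref{open} persists, and the roots of the $q_a$ remain distinct along each $\mu_{ab}$ and trace out the same braids. We keep the names $t_a^\pm$ for the roots at $s=0$. Genericity means that the $v_i$ span a space $S$ of dimension $\min(d,n-1)$, and that the $x_i$ and $v_i$ together span a space of dimension $\min(d,2n-2)$. This is the point at which we verify Theorem \ref{rank}.

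Let $\xi$ be a real tangent vector there that annihilates $H_0$ and the $R_j$. The functions $R_j$ are $i$ times real functions if $R$ is imaginary on real points, and real if $R$ is real. The latter is the case, because complex conjugation interchanges $\delta_+$ and $\delta_-$ and reverses their orientations. So real vectors suffice to compute the rank. We must show that $\xi$ is the sum of an infinitesimal rotation and a multiple of $X_{H_0}=(v,0)$. Such sums form a space of dimension at most $\nu$.

The first step separates the terms of $R$.

\begin{Lemma}\label{residue}
For all adjacent pairs $a,b$, the derivative along $\xi$ of
\begin{equation}\label{res}
\frac{y_a\cdot v_b}{|v_a|\,|v_b|^3\,Q_a}+\frac{y_b\cdot v_a}{|v_b|\,|v_a|^3\,Q_b}
\end{equation}
vanishes identically in $s$.
\end{Lemma}

\begin{proof}
For adjacent $a,b$, let $E_{ab}$ be the affine curve $u^2=q_a(t)\,q_b(t)$, where $u=r_ar_b$. It is a torus with two punctures. We distinguish the puncture at which $u\sim|v_a|\,|v_b|\,t^2$. The curve carries the holomorphic differential
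$$\eta_{ab}=\frac{p_a\cdot p_b}{\ell_a\ell_b}\,\frac{dt}u.$$
Take $\mathcal H=\bigoplus H_1(E_{ab},\C)$ at $s=0$, with one three-dimensional summand for each unordered couple of adjacent pairs. A class $\theta=(\theta_{ab})\in\mathcal H$ has the period $I_\theta=\sum\int_{\theta_{ab}}\eta_{ab}$, which is holomorphic in $(x,v,s)$ near our point and $s=0$.

Let $\mathcal H_\xi$ be the subspace of those $\theta$ for which $\xi I_\theta$ vanishes identically in $s$. By analytic continuation in $s$, it is invariant under the monodromy along every $\mu_{ab}$. By (\ref{GG}--\ref{WR}) and \eqref{Rj}, it contains the class $\theta^0$ with components
$$\theta^0_{ab}=2\beta_{ab}\,\kappa_a\kappa_b\,(\delta_+-\delta_-).$$
Here the circles are lifted to the sheet of the distinguished puncture, and the coefficient is nonzero.

We use two standard facts about double covers, \cite{AGV}. First, $H_1(E_{ab},\Z/2)$ is the group of even subsets of the four branch points. The lift of an arc joining two of them, or of a circle enclosing exactly two, represents that pair. The intersection number modulo $2$ is the number of common points. Second, when two branch points go once around each other, the Picard--Lefschetz formula gives the monodromy
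$$\theta\longmapsto\theta\pm2\,(\theta\cdot e)\,e,$$
where the vanishing cycle $e$ is the lift of an arc joining them.

Fix adjacent $a,b$. The loop $\mu_{ab}$ acts only on the summand $H_1(E_{ab})$. Its vanishing cycle $e_{ab}$ represents $\{t_a^+,t_b^-\}$, whereas $\delta_+$ represents $\{t_a^+,t_b^+\}$. So $\delta_+\cdot e_{ab}$ is odd. Since $\delta_++\delta_-$ is homologous to a loop around a puncture,
$$(\delta_+-\delta_-)\cdot e_{ab}=2\,\delta_+\cdot e_{ab}\neq0.$$
Subtracting $\theta^0$ from its image under $\mu_{ab}$, we find that $e_{ab}\in\mathcal H_\xi$.

On $H_1(E_{ab})$, the loops $\mu_{aa}$ and $\mu_{bb}$ have vanishing cycles representing $\{t_a^+,t_a^-\}$ and $\{t_b^+,t_b^-\}$. Both meet $e_{ab}$ an odd number of times, so both belong to $\mathcal H_\xi$. The three cycles are independent modulo $2$, and therefore span $H_1(E_{ab},\C)$.

In particular, $\xi$ annihilates the residue of $\eta_{ab}$ at the distinguished puncture. Write $x_a+sw_a+tv_a=y_a+t'v_a$, where $t'-t$ is independent of $t$. Then $p_a=t'|v_a|^2y_a-Q_av_a$ and $q_a=Q_a+t'^2|v_a|^2$, so that
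$$\frac{p_a}{\ell_ar_a}=\frac{y_a}{|v_a|\,Q_a}-\frac{v_a}{|v_a|^3\,t}+O(t^{-2}).$$
Hence the residue is \eqref{res}, up to sign.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rank}]
Apply $\xi$ to the two terms of \eqref{res}. By \eqref{open}, the results are rational functions of $s$ that vanish at infinity and have no common pole. Their sum is zero, so each is zero:
\begin{equation}\label{single}
\xi\left(\frac{y_a\cdot v_b}{|v_a|\,|v_b|^3\,Q_a}\right)=0\qquad\text{for all adjacent }a,b.
\end{equation}

Let $a,b,b'$ be the sides of a triangle. As $y_a$ is orthogonal to $v_a$, we have $y_a\cdot v_b=\pm\,y_a\cdot v_{b'}$, and this function of $s$ is not zero. Dividing the function in \eqref{single} by the one for $a,b'$, we see that $\xi$ annihilates $|v_b|/|v_{b'}|$. Thus all the $|v_a|$ have the same logarithmic derivative. Since $H_0$ is a positive linear combination of the $|v_a|^2$ and $\xi H_0=0$, that derivative is zero. So $\xi$ preserves the interpoint distances of the velocities, and hence their Gram matrix.

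Recall that, if $N$ vectors in $\R^d$ have rank $\min(N,d)$, any first order variation that preserves their Gram matrix is an infinitesimal rotation. Apply this to the $n-1$ vectors $v_i-v_n$. After subtracting an infinitesimal rotation from $\xi$, which does not affect \eqref{single}, we may assume that $\xi=(\dot x,0)$.

Fix $a$, and abbreviate $y=y_a(s)$ and $\dot y=\dot x_a^\perp$. Equation \eqref{single} now reads
\begin{equation}\label{last}
(\dot y\cdot u)\,(y\cdot y)=2\,(y\cdot u)\,(y\cdot\dot y)
\end{equation}
for $u=v_b$, with $b$ adjacent to $a$. It holds trivially for $u=v_a$, and therefore for all $u\in S$. Now $w_a$ is a linear combination of the $v_i$, so $w_a^\perp$ is a nonzero vector of $S$. Taking $u=w_a^\perp$ and comparing the coefficients of $s^2$ in \eqref{last} gives $\dot y\cdot w_a^\perp=0$. The same coefficient for general $u$ then shows that $\dot y$ is orthogonal to $S$. Returning to $u=w_a^\perp$, we obtain $y\cdot\dot y=0$, and so $x_a\cdot\dot y=0$.

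The orthogonal projection of $\dot x_a$ to $S$ is thus a multiple of $v_a$. Adding around a triangle, whose velocities are not collinear, shows that the multiple is the same for all $a$. Subtract this multiple of $(v,0)$ from $\xi$. Then every $\dot x_a$ is orthogonal to $S$ and to $x_a$. So $\xi$ preserves the Gram matrix of the $2n-2$ vectors $x_i-x_n$, $v_i-v_n$, and is an infinitesimal rotation.
\end{proof}

\section{Symmetry Operators.}

We now deduce Theorem \ref{quantum} by counting dimensions. Use orthonormal coordinates on $X$, and identify velocities with momenta. For $\hbar>0$, a differential operator on $\Omega$ of order at most $l$ has a Weyl symbol $q(x,v)=q_0+\cdots+q_l$, where $q_j$ is a homogeneous polynomial of degree $j$ in $v$. The operator commutes with $-\frac12\hbar^2\Delta-U$ if and only if
\begin{equation}\label{moyal}
v\cdot\partial_xq+\sum_{|\alpha|\text{ odd}}\frac{(i\hbar/2)^{|\alpha|-1}}{\alpha!}\;\partial_x^\alpha U\;\partial_v^\alpha q=0.
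\end{equation}
Let $\mathcal Q_l(\hbar)$ be the space of smooth solutions of \eqref{moyal} on $\Omega$ of degree at most $l$. When $\hbar=0$, these are the first integrals of \eqref{newton} that are polynomial in the velocities.

\begin{Lemma}\label{limit}
The elements of $\mathcal Q_l(0)$ are real analytic, and $\dim\mathcal Q_l(1)\leq\dim\mathcal Q_l(0)<\infty$.
\end{Lemma}

\begin{proof}
Equation \eqref{moyal} expresses $v\cdot\partial_xq_j$ in terms of the undifferentiated coefficients of the $q_{j'}$ with $j'\geq j+2$. The operator $v\cdot\partial_x$ is injective on polynomials of bidegree $(j+1,j)$ in $(x,v)$, because, together with $x\cdot\partial_v$, it generates an action of $\mathfrak{sl}_2$. Hence the $x$-derivatives of $q_j$ of order $j+1$ are linear combinations of those of $v\cdot\partial_xq_j$ of order $j$.

It follows that all derivatives of order $l+1$ of the coefficients of $q$ are linear combinations of derivatives of order at most $l$. The coefficients of these combinations are analytic in $x$ and polynomial in $\hbar$. So the $l$-jet of $q$ satisfies a linear ordinary differential equation along any path in $\Omega$. In particular, $q$ is analytic, and is determined by its $l$-jet at one point.

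The dilation $x\mapsto\hbar^2x$ shows that $\dim\mathcal Q_l(\hbar)$ is the same for all $\hbar>0$. Choose bases whose $l$-jets at a fixed point are orthonormal, and let $\hbar\to0$ along a sequence for which these jets converge. By continuous dependence for the differential equation above, the basis elements converge locally uniformly, with their derivatives, to linearly independent elements of $\mathcal Q_l(0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quantum}]
We first show that every $q\in\mathcal Q_l(0)$ is a polynomial in $H$ and $L$. The substitution $v\mapsto iv$ turns polynomial first integrals for $U$ into those for $-U$, so we may assume that the multiplier is positive. Then $q$ is classical, by Theorem \ref{general}.

Since $d\leq n$, the function $H_0$ and all $\binom d2$ components of $L$ are independent. Taking the terms of highest degree in $v$ in the relation $dq\wedge dH\wedge\bigwedge dL=0$, we obtain
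\begin{equation}\label{top}
dq_l\wedge dH_0\wedge\textstyle\bigwedge dL=0.
\end{equation}
Moreover $v\cdot\partial_xq_l=0$, so $q_l$ is a polynomial in $x$ as well, by the proof of Lemma \ref{limit}. Thus \eqref{top} holds on the complexified phase space.

In normalized Jacobi coordinates, $H_0=\frac12\sum v_j\cdot v_j$ and $L=\sum x_j\wedge v_j$, with $1\leq j\leq n-1$. On the set where the $v_j$ have rank at least $d-1$, the map $(H_0,L)$ is a submersion. Each of its fibers is an affine bundle over a Zariski open subset of an irreducible quadric, and so is connected. By \eqref{top}, $q_l$ is constant on these fibers.

This submersion has a polynomial section. Indeed, let $e_1,\ldots,e_{d-2}$ be orthonormal, and let $e_\pm$ be null vectors orthogonal to them, with $e_+\cdot e_-=1$. Put
$$v_j=e_j\quad(j\leq d-2),\qquad v_{d-1}=e_++\mu e_-,\qquad v_j=0\quad(j\geq d).$$
Then $H_0=\mu+\frac12(d-2)$. The basis $v_1,\ldots,v_{d-1},e_-$ has constant determinant, and each of its basic bivectors contains some $v_j$. So any bivector can be written as $\sum x_j\wedge v_j$, with the $x_j$ depending polynomially on it and on $\mu$.

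Consequently $q_l=\Phi(H_0,L)$, where $\Phi$ is a polynomial, homogeneous of weight $l$ when $H_0$ has weight $2$ and $L$ has weight $1$. Subtracting $\Phi(H,L)$ from $q$ lowers the degree, and our assertion follows by induction.

Thus $\dim\mathcal Q_l(0)$ is the number of monomials in $H,L$ of weight at most $l$. The corresponding ordered monomials in $\widehat H,\widehat L$ have order at most $l$ and commute with $\widehat H$. They are linearly independent, because the principal symbols $H_0,L$ are algebraically independent. By Lemma \ref{limit}, they span all commuting operators of order at most $l$.
\end{proof}

\section{Future Directions.}

Our argument needs the scale invariant combination of energy and angular momentum to vary. It therefore does not exclude a real analytic integral defined only on a single joint level of $H$ and $L$. Nor does it treat the level $L=0$ by itself, which is the radial system on the Euclidean distance cone of \cite{MTE,GO}. There the Kepler ellipses are not available, and one would need another family of real periodic orbits whose return maps branch at a regular point of the phase space.

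It would also be interesting to determine the whole Lie algebra generated by $W$ and $R$, rather than just its rank. Does it contain, after completion, every Hamiltonian that commutes with $H_0$ and $L$? If so, one should be able to rule out invariant analytic foliations and tensor fields other than the evident ones. Finally, the classification of the invariant algebraic \emph{subvarieties}, which is Problem 3 in \cite{ACS} and is closely tied to Saari's conjecture, concerns exceptional orbits that a first integral does not see. It is not addressed by the results proved here.

\end{document}
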